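\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\St}{\mathrm{St}}
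\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Symplectic cycles on compact Unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cusp forms on the quasi-split group $\U_{2n}$ have no period on $\Sp_{2n}$. We consider anisotropic forms of this pair, and show that each Arthur parameter $\Pi\boxtimes\St_2$ of trivial weight carries exactly one cuspidal representation with a nonzero symplectic period. We deduce the Hodge conjecture for a family of classes of codimension $n(n-1)/2$ on compact Shimura varieties of signature $(n,n)$, for every $n$. These are the classes attached to the cohomological representation with Levi subgroup $\U(1,1)^n$. The level is arbitrary at split places and maximal at the others. The proof compares two relative trace formulas, with a Thom form as the test function at infinity.
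\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H\subset G$ be reductive groups over a number field $k$ with adele ring $\A$. One of the oldest reasons for studying the period integrals
$$\cP(\varphi)=\int_{H(k)\bs H(\A)}\varphi(h)\,dh$$
of automorphic forms on $G$ is geometric. If $G$ and $H$ both define Shimura varieties, then $H$ gives algebraic cycles on the Shimura variety of $G$, and the periods decide which cohomology classes these cycles account for. This is how Harder, Langlands and Rapoport [HLR] approached the Tate conjecture for Hilbert modular surfaces.

For $(\GL_{2n},\Sp_{2n})$, Jacquet and Rallis [JR] proved that the periods of cusp forms vanish, and Offen [Of] determined the distinguished residual spectrum. Dijols and Prasad [DP] proved the vanishing on cusp forms for $(\U_{2n},\Sp_{2n})$, with $\U_{2n}$ quasi-split. They also conjectured that distinction is governed by Arthur parameters in which $\SL_2(\C)$ acts through representations of even dimension. This pair has since been studied locally by Mitra and Offen [MO]. Recently Li and Liu [LL] compared the geometric side of its relative trace formula with one for $\GL_{2n}$. All these works concern the split symplectic group. However, for $n=2$, Dijols and Prasad found by theta correspondence that supercuspidal representations of $\SO(4,2)$ can be distinguished by the non-split group $\SO(4,1)$. This suggests looking for distinguished cusp forms using inner forms of $\Sp_{2n}$.

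Let $k$ be totally real, let $K/k$ be a CM extension, and let $G$ be the unitary group of a hermitian space of dimension $2n\geq4$. We assume throughout that:
\begin{enumerate}
\item $G$ is compact at a nonempty set $\Sigma$ of real places, of even cardinality;
\item $G$ has signature $(n,n)$ at the remaining $r$ real places;
\item $G$ is quasi-split at every finite place.
\end{enumerate}
(For odd $n$, the parity of $|\Sigma|$ is forced by the other conditions.) Then $G$ contains an inner form $H$ of $\Sp_{2n}$. We prove in Theorem \ref{period} that for each Arthur parameter $\Pi\boxtimes\St_2$ of trivial weight, with $\Pi$ generic on $\GL_n(\A_K)$, exactly one cuspidal representation of $G(\A)$ with this parameter has a nonzero period on $H$. We identify this representation, and factorize its period.

Now let $r\geq1$. The Shimura varieties $Y$ of $G$ are smooth and projective of dimension $rn^2$, and $H$ gives cycles of codimension $rm$ on them, where $m=n(n-1)/2$. Let
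$$H^{\st}(Y)\subset H^{2rm}(Y,\C)$$
be the summand in Matsushima's formula which belongs, at each of the $r$ places, to the cohomological representation of $\U(n,n)$ with Levi subgroup $\U(1,1)^n$. We call it the \emph{staircase part}, after the Young diagram $(n-1,\dots,1)$ of this representation. It is defined over $\Q$ and has type $(rm,rm)$, so the Hodge conjecture predicts that it is spanned by algebraic cycles. Our main result, Theorem \ref{hodge}, is that \emph{this is true, and the cycles coming from $H$ suffice, whenever the level is the standard maximal compact subgroup at the finite places not split in $K$.} The level at split places is arbitrary, and the dimension of $H^{\st}(Y)$ is unbounded.

The closest earlier results on the Hodge conjecture for unitary Shimura varieties are those of Bergeron, Millson and Moeglin [BMM]. They use theta lifts and the cycles of Kudla and Millson, and treat cohomological representations whose Levi subgroup has one non-compact factor. Ours has $n$ such factors. For $n=2$ and $r=1$ the staircase classes are divisor classes, and our theorem is a form of the Noether--Lefschetz theorem for $\SO(4,2)$, cf.\ [BLMM]. For $n\geq3$ their algebraicity was, to our knowledge, not known. Tong and Wang [TW] showed that cycles of symmetric subgroups can have nonzero components in cohomological representations at deep level. Such results do not say which classes the cycles span.

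As $G$ is anisotropic, it has no Eisenstein series with which to compute periods. We therefore compare its relative trace formula with that of the quasi-split pair, where the vanishing theorem of [DP] leaves a single term for each $\Pi$. The idea of reaching a compact Shimura variety in this way is due to Jacquet and Lai [JL], [La], who used it for surfaces. Two local problems arise. At the places of $\Sigma$ we must transfer the constant function from $\U(2n)$ to $\U(n,n)$, and we do so by a Thom form. Mihatsch, Sankaran and Yang [MSY] used Kudla--Millson forms in a similar way for the Jacquet--Rallis trace formula. At one finite place we must discard the singular orbits without losing the spectral term, and this is done with Jacquet modules.

The last two sections use the endoscopic classification [Mok], [CZ1], [CZ2]. The results on which it was conditional are proved in the preprints [AGIKMS] and [HD]. We make no claim about Hodge classes outside the staircase part.

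\section{Notation}

We write $G_v=G(k_v)$ and $[G]=G(k)\bs G(\A)$. Parabolic induction is normalized. The irreducible representation of $\SL_2(\C)$ of dimension $d$ is denoted by $\St_d$.

Let $D$ be the quaternion algebra over $k$ ramified exactly at $\Sigma$. Let $*$ be the conjugate transpose on $M_n(D)$, extended $K$-linearly to $M_n(D)\otimes K$, and let $\theta$ be the Galois involution of $K/k$ acting on the second factor. Put
$$G=\{g\in M_n(D)\otimes K \mid g\,\theta(g)^*=1\},\qquad H=G^\theta=\{h\in M_n(D)\mid hh^*=1\}.$$
Since $K$ splits $D$, the group $G$ is the unitary group of a hermitian space of dimension $2n$. By the Hasse principle it is the group of the introduction.

Replacing $D$ by $M_2(k)$ gives the quasi-split pair $G'=\U(W\otimes K)$, $H'=\Sp(W)$, where $W$ is a symplectic space of dimension $2n$. For $v\notin\Sigma$ we identify $(G_v,H_v)$ with $(G'_v,H'_v)$, together with their Haar measures, by isomorphisms $D_v\cong M_2(k_v)$ which are integral for almost all $v$. For finite $v$, the \emph{standard} maximal compact subgroup $\cU^0_v\subset G_v$ is the stabilizer of $\Lambda_v\otimes\mathcal O_K$, where $\Lambda_v\subset W_v$ is a self-dual lattice.

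Let $\Sc_v=C_c^\infty(H_v\bs G_v)$, where at real places we take only functions finite under a maximal compact subgroup. Let $\Sc$ be the restricted tensor product with respect to the characteristic functions $1_v$ of $H_v\cU_v^0$. Define $\Sc'_v$ and $\Sc'$ similarly for $G'$. For $f\in\Sc$ put $\Theta_f(g)=\sum_{\gamma\in H(k)\bs G(k)}f(\gamma g)$, and similarly for $f\in\Sc'$. For a bounded function $\varphi$ on $[G]$, and likewise on $[G']$,
\begin{equation}\label{unfold}
\langle\varphi,\Theta_f\rangle=\int_{H(\A)\bs G(\A)}\cP(g\cdot\varphi)\,\overline{f(g)}\,dg.
\end{equation}

Let $\cF$ be the set of isobaric sums $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_t$ on $\GL_n(\A_K)$ such that:
\begin{itemize}
\item the $\Pi_i$ are distinct unitary cuspidal representations of groups $\GL_{n_i}(\A_K)$, and the Asai $L$-function of each has a pole at $s=1$;
\item at each archimedean place, $\Pi$ is induced from the characters $(z/\bar z)^{n+1-2j}$, $1\le j\le n$.
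\end{itemize}
The second condition is what we mean by trivial weight. Each $\Pi_i$ is conjugate self-dual and has a nonzero period on $\GL_{n_i}(\A)$, by [Fl1], [FZ]. It is everywhere tempered, by [Car] applied to a twist.

For $\Pi\in\cF$ and any place $v$, let $I_v$ be the representation of $G'_v$ induced from $\Pi_v|\det|_K^{1/2}$ on the Siegel parabolic $P_0$. It is a standard module, and we denote its Langlands quotient by $\pi_v(\Pi)$. Let $\pi(\Pi)$ be the representation of $G(\A)$ which is trivial at $\Sigma$ and is $\pi_v(\Pi)$ elsewhere.

The representation $\Pi_v$ has a nonzero $\GL_n(k_v)$-invariant linear form $\beta_v$, obtained from those of the $\Pi_{i,v}$ by integration over the closed orbit. It is unique up to a scalar, by [Fl2], [AG]. Hence
$$\ell_v(\phi)=\int_{(P_0\cap H')_v\bs H'_v}\beta_v(\phi(h))\,dh$$
is a nonzero $H'_v$-invariant form on $I_v$. Let $I_v^h$ be the hermitian dual of $I_v$. We define a nonzero equivariant map $J_v:\Sc'_v\to I_v^h$ by
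$$(\phi,J_vf)=\int_{H'_v\bs G'_v}\ell_v(g\cdot\phi)\,\overline{f(g)}\,dg .$$

Finally, $S$ denotes a sufficiently large finite set of places containing the real ones, and $\T^S$ the spherical Hecke algebra outside $S$. We regard $\Sc_S=\bigotimes_{v\in S}\Sc_v$ as a subspace of $\Sc$ by means of the $1_v$, and similarly for $\Sc'_S$. The representations $\pi_v(\Pi)$ define a character $\lambda_\Pi$ of $\T^S$. In both $L^2([G])$ and $L^2([G'])$, we write $E$ for the orthogonal projection onto the vectors which are spherical outside $S$ and have eigencharacter $\lambda_\Pi$.

\section{Regular orbits}

This section describes the geometric side of the two trace formulas. For the quasi-split pair, results of the same kind are in [LL].

Let $F$ be $k$ or one of its completions. Hermitian forms over $D\otimes F$ are classified by their rank and their signatures at $\Sigma$, and signature $(p,q)$ over $D$ becomes $(2p,2q)$ over $K$. So $H^1(F,H)\to H^1(F,G)$ has trivial kernel. Therefore $\gamma\mapsto\gamma\gamma^*$ identifies $G(F)/H(F)$ with $X(F)$, where
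$$X=\{x\in G\mid x^*=x\}.$$
The group $H$ acts on $X$ by conjugation, and the stabilizer of $\gamma\gamma^*$ is $H_\gamma=H\cap\gamma H\gamma^{-1}$.

The reduced characteristic polynomial of $x\in X(F)$ is the square of a monic polynomial $p_x\in(K\otimes F)[T]$ of degree $n$, and $p_x(x)=0$. We call $x=\gamma\gamma^*$, and also $\gamma$, \emph{regular} if $p_x$ is separable.

Call a monic separable polynomial $p$ of degree $n$ \emph{admissible} if $p(0)$ is invertible and the semilinear involution $T\mapsto T^{-1}$ descends to $(K\otimes F)[T]/(p)$. The fixed algebra $L_p$ is then \'etale of degree $n$ over $F$. We say that $p$ is \emph{elliptic} at a real place if $L_p$ becomes $\R^n$ there. This means that the roots of $p$ lie on the unit circle.

\begin{lemma}\label{orbits}
The map $\gamma\mapsto p_{\gamma\gamma^*}$ is a bijection from the regular double cosets in $H(F)\bs G(F)/H(F)$ onto the admissible polynomials which are elliptic at every real place of $F$ where $D$ ramifies. For $G'$ it is a bijection onto all admissible polynomials. The group $H_\gamma$ is ${\rm Res}_{L_p/F}\SL_1(D\otimes L_p)$, and $H'_\gamma$ is ${\rm Res}_{L_p/F}\SL_2$.
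\end{lemma}

\begin{proof}
Let $x\in X(F)$ be regular with polynomial $p$. As $\theta(x)=x^{-1}$, the $\theta$-fixed part of the algebra generated by $x$ is a copy of $L_p$ in $M_n(D\otimes F)$. It consists of elements fixed by $*$, and makes $(D\otimes F)^n$ a free module of rank one over $D\otimes L_p$. Conversely, any such embedding of $L_p$, extended $K$-linearly, takes $T$ to an element of $X(F)$ with polynomial $p$.

Given the embedding, the hermitian form on $(D\otimes F)^n$ is the trace of a unique form of rank one over $D\otimes L_p$. This gives the stabilizer. It also shows that the orbits with polynomial $p$ correspond to those classes $a\in L_p^\times/{\rm Nrd}(D\otimes L_p)^\times$ for which the trace of the form $\langle a\rangle$ is positive definite wherever $D$ ramifies.

By the theorem on reduced norms, the class $a$ is given by its signs at the real places of $L_p$ above those where $D$ ramifies. The trace form is positive definite exactly when all these signs are positive and no complex place of $L_p$ lies above a ramified place. So there is one orbit if $p$ is elliptic at those places, and none otherwise. The same argument applies to $M_2(k)$.
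\end{proof}

\begin{lemma}\label{L2}
For $f\in\Sc'$, the function $\Theta_{|f|}$ belongs to $L^2([G'])$.
\end{lemma}

\begin{proof}
Let $X'$ be the analogue of $X$ for $G'$. After unfolding one factor of $\|\Theta_{|f|}\|^2$, it is enough to show that
$$\int_{[H']}\sum_{x\in X'(k)}\Phi(h^{-1}xh)\,dh<\infty$$
for nonnegative $\Phi\in C_c(X'(\A))$. Only finitely many polynomials $p_x$ occur in the sum, so we may fix one of them, say $p$.

Choose $\xi\in K$ of norm one with $p(\xi)\neq0$, and $\delta\in K^\times$ of trace zero. On the set where $p_x=p$, the map $x\mapsto\delta(x+\xi)(x-\xi)^{-1}$ is injective and is given by a fixed polynomial in $x$. It takes values in $\mathfrak s=\{y\in M_{2n}(k)\mid y^*=y\}$. So the sum is at most $\sum_{y\in\mathfrak s(k)}\Phi_1(h^{-1}yh)$ for some $\Phi_1\in C_c(\mathfrak s(\A))$.

The nonzero weights of $\mathfrak s\cong\Lambda^2W$ are the short roots of $H'$. Hence on a Siegel set, with torus coordinate $a$, the last sum is bounded by a constant times the product of the $\alpha(a)$ over the short positive roots. The measure contributes $\prod_{\alpha>0}\alpha(a)^{-1}$. What remains is the product of the $\alpha(a)^{-1}$ over the long positive roots, which is integrable on the positive chamber.
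\end{proof}

Fix invariant volume forms on $\SL_1(D)$ and $\SL_2$ over $k$ which correspond under the inner twist. Together with the self-dual measures on the completions of $L_p$, they give Haar measures on the local stabilizers. The product of these is the Tamagawa measure, for which $[H_\gamma]$ and $[H'_\gamma]$ have volume $1$. For $f_1,f_2\in\Sc_v$ and regular $\gamma$ with polynomial $p$, put
$$O_p(f_1,f_2)=\int_{H_{\gamma,v}\bs G_v}f_1(g)\,\overline{f_2(\gamma^{-1}g)}\,dg ,$$
and similarly for $G'$. By Lemma \ref{orbits} this depends only on $p$. The integrand has compact support, because regular orbits are closed.

We say that $(f_1,f_2)$ is a \emph{regular pair} if $g_1g_2^{-1}$ is regular whenever $f_1(g_1)f_2(g_2)\ne0$. Let $f_1,f_2$ be pure tensors in $\Sc$, or in $\Sc'$, which form a regular pair at one place. Unfolding gives
\begin{equation}\label{geom}
\langle\Theta_{f_1},\Theta_{f_2}\rangle=\sum_p\prod_vO_p(f_{1,v},f_{2,v}),
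\end{equation}
where $p$ runs over the polynomials of Lemma \ref{orbits} for $F=k$. The sum converges absolutely, by the compactness of $[G]$ in the first case and by Lemma \ref{L2} in the second.

\section{Periods on the quasi-split group}

Here we compute $E\Theta_f$ on $G'$. The method is the familiar one of unfolding pseudo-Eisenstein series, as in [JR] and [LO]. The first part of Proposition \ref{pseudo} is due to Wang and Xin (see the introduction of [LL]), and is proved here along with the second.

Let $P=MN$ be a standard parabolic of $G'$, with $M=\prod_j\GL_{m_j}(K)\times\U(W_0\otimes K)$. Let $A_M$ be the identity component of the real points of the maximal $\Q$-split torus in the center of $M$, so that $M(\A)=A_M\times M(\A)^1$. Let $\sigma$ be a cuspidal representation of $M(\A)$ trivial on $A_M$.

We consider smooth functions $\phi$ on $N(\A)M(k)\bs G'(\A)$ which have compact support in the $A_M$-direction and belong to $\sigma$ along $M(\A)^1$. Put $\cE_\phi(g)=\sum_{P(k)\bs G'(k)}\phi(\gamma g)$. The series of absolute values is bounded. One has $L^2([G'])=\bigoplus_\chi L^2_\chi$, where $\chi$ runs over the associate classes of pairs $(M,\sigma)$, and $L^2_\chi$ is the closed span of the corresponding $\cE_\phi$; see [MW, II.1--2].

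\begin{proposition}\label{pseudo}
If $W_0\neq0$, then $\cP(\cE_\phi)=0$. If $W_0=0$ and $\sigma=\Pi_1\otimes\dots\otimes\Pi_t$, for some ordering of the constituents of $\Pi\in\cF$, then
$$\cP(\cE_\phi)=\ell(\hat\phi).$$
Here $\phi\mapsto\hat\phi$ is an equivariant surjection onto $\bigotimes_vI_v$, and $\ell$ is a nonzero multiple of $\bigotimes_v\ell_v$.
\end{proposition}

\begin{proof}
The period is a sum over the $H'(k)$-classes of parabolics $Q$ conjugate to $P$. The term of $Q$ is the integral of a translate of $\phi$ over $(Q\cap H')(k)\bs H'(\A)$. Let $N_Q$ be the unipotent radical of $Q$, and $R$ that of $Q\cap\theta Q$.

The image of $Q\cap\theta Q$ in $Q/N_Q$ is a parabolic subgroup, whose unipotent radical $\bar R$ is the image of $Q\cap\theta N_Q$. If $Z$ lies in the Lie algebra of $Q\cap\theta N_Q$, then $Z+\theta Z$ lies in that of $R^\theta$ and has the same image as $Z$. So the normal subgroup $R^\theta$ of $Q\cap H'$ maps onto $\bar R$. If $\bar R\neq1$, the integral over $[R^\theta]$ vanishes by cuspidality.

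Suppose that $\bar R=1$. Then a $\theta$-stable Levi factor $M_Q$ of $Q\cap\theta Q$ is a Levi factor of $Q$, and $Q\cap H'=M_Q^\theta\ltimes R^\theta$ with $R^\theta\subset N_Q$. Under $M_Q$ we have a decomposition into inequivalent summands
$$W\otimes K=\bigoplus_j(Y_j\oplus Y_j^\vee)\oplus Y_0,$$
where $Q$ is the stabilizer of the flag $Y_1\subset Y_1\oplus Y_2\subset\cdots$. The involution $\theta$ permutes these summands. It preserves $Y_0$, which is the only one that is not isotropic.

If $Y_0\neq0$, then $\Sp(Y_0^\theta)$ is a factor of $M_Q^\theta$. The integral over this factor vanishes by the global theorem of [DP, \S5], which says that cusp forms on a quasi-split unitary group have no symplectic period. This proves the first assertion.

Now let $\sigma=\bigotimes\Pi_i$. If $\theta Y_j=Y_j^\vee$, then $M_Q^\theta$ has the factor ${\rm Res}_{K/k}\Sp(Y_j)$, and the integral vanishes by the theorem of [JR] on cusp forms. If $\theta Y_j$ is $Y_i$ or $Y_i^\vee$ with $i\neq j$, then $M_Q^\theta$ has a factor $\GL_{n_j}(K)$ embedded as $(g,\bar g)$ or $(g,{}^tg^{-1})$. Since $\Pi_i$ is conjugate self-dual, in both cases the integral over $\GL_{n_j}(\A_K)^1$ pairs $\Pi_j$ with $\Pi_i^\vee$. It vanishes because $\Pi_i\not\cong\Pi_j$.

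In the remaining case the flag is defined over $k$. Such flags form a single orbit, that of $P$. On $M^\theta=\prod\GL_{n_i}$ we have $\delta_{P\cap H'}=\delta_P^{1/2}|\det|_K^{1/2}$. By the Iwasawa decomposition of $H'(\A)$, with maximal compact subgroup $\cK_{H'}$, this orbit contributes
$$\int_{\cK_{H'}}\int_{[M^\theta]^1}\hat\phi(xy)\,dx\,dy,\qquad
\hat\phi(g)=\int_{A_M}\phi(ag)\,\delta_P(a)^{-1/2}|\det a|_K^{-1/2}\,da .$$
The function $\hat\phi$ is an arbitrary element of $\Ind_P^{G'}(\sigma|\det|_K^{1/2})$, which is $\bigotimes I_v$ by induction in stages. The inner integral is the product of the periods of the $\Pi_i$. It is nonzero, and it factorizes by local uniqueness. The uniqueness of $\beta_v$ then identifies the resulting form with a multiple of $\bigotimes\ell_v$.
\end{proof}

In particular, $\ell_v$ is nonzero on the spherical vector for almost all $v$. We take $S$ large enough for this to hold outside $S$.

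\begin{proposition}\label{residual}
Let $\Pi\in\cF$. For every $v$, the image of $J_v$ is unitary and isomorphic to $\pi_v(\Pi)$, and $\ell_v$ factors through $\pi_v(\Pi)$. There is a constant $c>0$ such that for pure tensors $f_1,f_2\in\Sc'_S$,
$$\langle E\Theta_{f_1},E\Theta_{f_2}\rangle=c\prod_{v\in S}\langle J_vf_{1,v},J_vf_{2,v}\rangle .$$
\end{proposition}

\begin{proof}
Let $\chi(\Pi)$ be the class of $\bigotimes\Pi_i$. It consists of the reorderings of this product. For $f\in\Sc'_S$, let $\Xi_f$ be the projection of $\Theta_f$ to $L^2_{\chi(\Pi)}$.

By \eqref{unfold} and Proposition \ref{pseudo}, for each ordering $\langle\cE_\phi,\Theta_f\rangle$ is a nonzero multiple of $(\hat\phi,Jf)$, where $J=\bigotimes J_v$. It follows that $\Xi_f$ is an eigenvector for $\lambda_\Pi$, and that $\Xi_f=0$ if and only if $Jf=0$.

Next we check that $E\Theta_f=\Xi_f$. The function $\Theta_f$ has no component in the spaces $L^2_\chi$ with $W_0\neq0$. For the other classes $\chi=(M,\sigma)$, Langlands' spectral decomposition shows that an eigencharacter of $\T^S$ in $L^2_\chi$ is that of a representation induced from $\bigotimes_j\sigma_j|\det|^{s_j}$. If this eigencharacter is $\lambda_\Pi$, the theorem of Jacquet and Shalika [JS] on isobaric sums shows that the $\sigma_j$ are the $\Pi_i$. So $\chi=\chi(\Pi)$.

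Thus $Jf\mapsto E\Theta_f$ is well defined and injective. It gives the image of $\bigotimes_{v\in S}J_v$ an invariant inner product. So the image of each $J_v$ is unitary and admissible, hence semisimple. But $I_v$ has a unique irreducible quotient, so $I_v^h$ has a unique irreducible submodule, the hermitian dual of $\pi_v(\Pi)$. This submodule must be the image of $J_v$. Being unitary, it is isomorphic to $\pi_v(\Pi)$.

The maximal submodule of $I_v$ therefore pairs to zero with every $J_vf$, and so is killed by $\ell_v$. The formula follows from the uniqueness of the invariant inner product on an irreducible representation.
\end{proof}

\section{A lemma on Jacquet modules}

We need regular pairs on which the spectral term does not vanish, and we find them at a split place. In this section $F$ is a $p$-adic field, $G=\GL_{2n}(F)$ and $H=\Sp_{2n}(F)$.

We identify $H\bs G$ with the space $\mathcal X$ of invertible alternating matrices, with the action $x\cdot g={}^tgxg$. Then $(f_1,f_2)$ is a regular pair if $\Pf(Tx-y)$ is separable for all $x\in{\rm supp}f_1$ and $y\in{\rm supp}f_2$.

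Let $P=MN$ be the upper triangular parabolic of type $(2,\dots,2)$, and let $P^-=MN^-$ be its opposite. The open $P$-orbit $\mathcal X^+$ consists of the $x$ whose upper left Pfaffians are all nonzero. The open $P^-$-orbit $\mathcal X^-$ is defined in the same way by the lower right Pfaffians.

Let $\chi=\bigotimes_i\chi_i\circ\det$ be a unitary character of $M$, and put $\pi=\Ind_P^G\chi$. This representation is irreducible. If $u$ is a split place at which $\Pi$ is unramified, then $\pi_u(\Pi)$ has this form.

\begin{lemma}\label{open}
No nonzero linear form on $C_c^\infty(\mathcal X\smallsetminus\mathcal X^+)$ transforms under $P$ by $\delta_P^{1/2}\chi$.
\end{lemma}

\begin{proof}
There are finitely many $P$-orbits. By Frobenius reciprocity, the orbit of $x$ carries such a form only if $\delta_{P_x}=\delta_P^{1/2}\chi^{-1}$ on the stabilizer $P_x$. As $\chi$ is unitary, it suffices to show that $\delta_{P_x}^2\neq\delta_P$ on $P_x$ when $x\notin\mathcal X^+$.

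We may take $x$ to be a monomial matrix. It then defines an involution $\iota$ of $\{1,\dots,2n\}$ without fixed points. Let $b(i)=\lceil i/2\rceil$ be the block containing $i$, and put
$$\epsilon(i)={\rm sgn}\big(b(\iota i)-b(i)\big).$$
Then $t\mapsto{\rm diag}(t^{\epsilon(i)})$ is a cocharacter $\epsilon$ of $P_x$. It is nontrivial because $x\notin\mathcal X^+$.

The involution $s$ of $G$ which fixes $\Sp(x)$ sends the root $e_i-e_j$ to $e_{\iota j}-e_{\iota i}$. It fixes $\epsilon$, and it acts trivially on the root spaces of the roots which it fixes. Let $\Phi$ be the set of roots of $P$. Since $P_x=(P\cap sP)^s$, the character $\delta_{P_x}^2\delta_P^{-1}$ takes $\epsilon(t)$ to $|t|^e$, where
$$e=\sum_{\alpha\in\Phi,\ s\alpha=\alpha}\langle\alpha,\epsilon\rangle-\sum_{\alpha\in\Phi,\ s\alpha\notin\Phi}\langle\alpha,\epsilon\rangle .$$
The first sum is $2\,\#\{i\mid\epsilon(i)=1\}$, which is positive. In the second sum, the roots of $N$ are permuted by $\alpha\mapsto-s\alpha$, so their contributions cancel. A root $e_i-e_j$ of $M$ occurs in it only if $b(\iota j)>b(\iota i)$, and then $\epsilon(i)-\epsilon(j)\leq0$. Hence $e>0$.
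\end{proof}

\begin{proposition}\label{regular}
For every nonzero equivariant map $J:C_c^\infty(\mathcal X)\to\pi$, there is a regular pair $(f_1,f_2)$ with $\langle Jf_1,Jf_2\rangle\neq0$.
\end{proposition}

\begin{proof}
Let $\pi_N^\chi$ be the direct summand of the normalized Jacquet module $\pi_N$ whose subquotients have the cuspidal support of $\chi$. It is nonzero by Frobenius reciprocity.

We claim that all its irreducible subquotients are equal to $\chi$. By the geometric lemma, the exponents of $\pi$ along the Borel subgroup are the shuffles of the ordered pairs $(\chi_i|\cdot|^{-1/2},\chi_i|\cdot|^{1/2})$. So no initial segment of an exponent has more entries of real part $\frac12$ than of real part $-\frac12$. Any other subquotient would have a twist of the Steinberg representation in some block, and the first such block would violate this condition.

The image of $C_c^\infty(\mathcal X^+)$ in $\pi_N$ is an $M$-submodule. If it did not contain $\pi_N^\chi$, the quotient of $\pi_N$ by it would map onto $\chi$. Since $J$ is surjective, this would contradict Lemma \ref{open}.

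The same argument applies to $P^-$ and $\bar\pi\cong\pi^\vee$. It shows that the image of $C_c^\infty(\mathcal X^-)$ in $(\pi^\vee)_{N^-}$ contains the summand dual to $\pi_N^\chi$ under Casselman's pairing. So there are $f^\pm\in C_c^\infty(\mathcal X^\pm)$ such that the images of $Jf^+$ and $\overline{Jf^-}$ pair nontrivially.

Let $a={\rm diag}(a_1I_2,\dots,a_nI_2)$ with $|a_1|>\dots>|a_n|$. By Casselman's theorem [Cas, \S4], for large $j$ the matrix coefficient $\langle\pi(a^{-j})Jf^+,Jf^-\rangle$ is given by the corresponding coefficient of the Jacquet modules. The latter is nonzero at $j=0$, and $a$ acts invertibly on a finite-dimensional space containing the image of $Jf^+$. So it is nonzero for infinitely many $j>0$.

The translate $a^{-j}\cdot f^+$ is supported on the matrices $a^jxa^j$ with $x\in{\rm supp}f^+$. Let $y\in{\rm supp}f^-$. For large $j$, the coefficient of $T^i$ in $\Pf(Ta^jxa^j-y)$ has the absolute value of its dominant term
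$$(a_1\cdots a_i)^{2j}\,\Pf(x_{[1,2i]})\,\Pf(y_{[2i+1,2n]}),$$
and these Pfaffians are bounded above and below on the two supports. By the Newton polygon, the $n$ roots have distinct absolute values. So $(a^{-j}\cdot f^+,f^-)$ is a regular pair for large $j$.
\end{proof}

\section{Thom forms as test functions}

In this section $G=\U(n,n)$ and $H=\Sp_{2n}(\R)$. We construct a transfer of the constant function on the compact group $\U(2n)$, and show that $J_v$ does not kill it.

\subsection{The staircase representation}
Choose coordinates in which the maximal compact subgroups are $\cK=\U(n)\times\U(n)$ and $\cK_H=\{(y,\bar y)\}$. The complexified tangent space of $\D=G/\cK$ at the origin is $\fp=M_n(\C)\oplus M_n(\C)$. That of $\D_H=H/\cK_H$ is the space $\fp_H$ of pairs of symmetric matrices. Thus $\D_H$ is a complex submanifold of codimension $m$.

Let $\fq$ be the parabolic subalgebra defined by ${\rm diag}(t,t)$ with $t_1>\dots>t_n$. Its Levi subgroup is $\U(1,1)^n$, and $\fq\cap\fp$ consists of the pairs of upper triangular matrices. Let $A_\fq$ be the corresponding unitary representation with trivial infinitesimal character. Let $V$ be the representation of $\U(n)$ of highest weight $(n-1,n-3,\dots,1-n)$, and put $\mu=V\boxtimes V$. We use the following facts from [VZ].
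\begin{itemize}
\item $\mu$ occurs once in $A_\fq$, and it is the only $\cK$-type common to $A_\fq$ and $\Lambda^\bullet\fp$.
\item $H^j(\fg,\cK;A_\fq)=\Hom_\cK(\Lambda^j\fp,A_\fq)$. This space has dimension one for $j=2m$, where its type is $(m,m)$, and also for $j=2m+2n=\dim_\R\D_H$.
\item $A_\fq$ is the Langlands quotient of the principal series induced from the characters $(z/\bar z)^{n+1-2j}|z|_\C^{1/2}$; see [VZ, Theorem 6.16]. Thus $A_\fq=\pi_v(\Pi)$ for every $\Pi\in\cF$ and every real place $v$.
\end{itemize}
Let $\alpha$ be a nonzero element of $\Hom_\cK(\Lambda^{2m+2n}\fp,A_\fq)$, and let $\xi_H$ generate the top exterior power of $\fp_H$.

\begin{lemma}\label{vector}
We have $\ell_v(\alpha(\xi_H))\neq0$.
\end{lemma}

\begin{proof}
A generator $\xi_\fq$ of the top exterior power of $\fq\cap\fp$ is a highest weight vector of the copy of $\mu$ in $\Lambda^{2m+2n}\fp$. Orthogonal projection from symmetric matrices to upper triangular matrices is bijective, so $\langle\xi_H,\xi_\fq\rangle\ne0$. Hence $\alpha(\xi_H)$ is a nonzero $\cK_H$-fixed vector of $\mu$. By Schur's lemma it is a multiple of $w_0=\sum e_i\otimes e_i$, where the $e_i$ form a real orthonormal basis of weight vectors of $V$, with $e_1$ the highest.

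The restriction of $I_v$ to $\cK$ is induced from the character $(t,t)\mapsto\prod t_j^{2(n+1-2j)}$. This weight has multiplicity one in $\mu$, with weight vector $e_1\otimes e_1$. So $\mu$ occurs once in $I_v$, through the functions $y\mapsto\langle yw,e_1\otimes e_1\rangle$ for $w\in\mu$.

The form $\beta_v$ is integration over ${\rm O}(n)$, so in this model $\ell_v$ is integration over $\cK_H$. Its value at $w_0$ is a positive multiple of $\langle w_0,e_1\otimes e_1\rangle=1$.
\end{proof}

\subsection{The test function}
The exponential map identifies $\D$ with the normal bundle of $\D_H$, on which $H$ acts properly. Choose an $H$-invariant real Thom form $\tau$ supported in a tube of finite radius. It is a closed $2m$-form with integral $1$ on each fibre.

Scaling the fibres gives Thom forms supported in arbitrarily thin tubes. These differ from $\tau$ by differentials of $H$-invariant forms supported in the original tube. We will use the usual properties of Thom forms [BT, \S6] on quotients of $\D$, always with integrands of compact support.

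Let $\omega$ be an invariant K\"ahler form on $\D$. By the hard Lefschetz theorem, $(b,b')\mapsto b\wedge\bar b'\wedge\omega^n$ is a nondegenerate $\cK$-invariant hermitian form on $\Lambda^{2m}\fp^*$. Choose an orthogonal basis $b_i$ for it, with squares $s_i=\pm1$. We view $\tau$ as a function from $H\bs G$ to $\Lambda^{2m}\fp^*$, and write $\tau=\sum\tau_ib_i$. Then $\tau_i\in\Sc'_v$.

\begin{proposition}\label{thom}
There is a constant $c>0$ such that for every admissible $p$,
$$\sum_is_i\,O_p(\tau_i,\tau_i)=\begin{cases}c&\text{if $p$ is elliptic,}\\0&\text{otherwise.}\end{cases}$$
\end{proposition}

\begin{proof}
Let $\gamma$ have polynomial $p$. The group $H_\gamma$ is a product of copies of $\SL_2(\R)$ and $\SL_2(\C)$, so it has a torsion-free cocompact lattice $\Gamma$. Up to a positive constant independent of $p$, the sum equals
\begin{equation}\label{inter}
\frac1{{\rm vol}(\Gamma\bs H_\gamma)}\int_{\Gamma\bs\D}\tau\wedge\gamma_*\tau\wedge\omega^n .
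\end{equation}
Closed tubes around $\D_H$ and $\gamma\D_H$ meet in a set which is compact modulo $\Gamma$, because the orbit is closed. So by Stokes' theorem, \eqref{inter} does not change when $\tau$ is made thinner.

If $\D_H$ meets $\gamma\D_H$, then $H\gamma H$ meets $\cK$. In that case $\gamma\gamma^*=\gamma\theta(\gamma)^{-1}$ is conjugate into $\cK$, and $p$ is elliptic. So if $p$ is not elliptic the two submanifolds are disjoint. By compactness, sufficiently thin tubes are then disjoint as well, and \eqref{inter} is zero.

If $p$ is elliptic, Lemma \ref{orbits} allows us to take $\gamma={\rm diag}(z,z)$, where $z$ is a unitary diagonal matrix with the $z_j^2$ distinct. Then $H_\gamma$ is the standard subgroup $\SU(1,1)^n$. The holomorphic tangent spaces of $\D_H$ and $\gamma\D_H$ at the origin are $\{Z\}$ and $\{zZz^{-1}\}$, with $Z$ symmetric. They meet in the diagonal matrices, and so they span $M_n(\C)$.

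Both submanifolds are complete and totally geodesic. Hence they meet transversally, exactly along the polydisc $\D_0$ of $\SU(1,1)^n$. The integral in \eqref{inter} is therefore $\int_{\Gamma\bs\D_0}\omega^n$. Its ratio to ${\rm vol}(\Gamma\bs H_\gamma)$ is positive and independent of $p$.
\end{proof}

\begin{proposition}\label{kappa}
The number $\kappa=\sum_is_i\langle J_v\tau_i,J_v\tau_i\rangle$ is nonzero.
\end{proposition}

\begin{proof}
The vector $J_v\tau=\sum J_v\tau_i\otimes b_i$ lies in $(A_\fq\otimes\Lambda^{2m}\fp^*)^\cK$. The $\cK$-type $\mu^\vee$ has multiplicity one in $\Lambda^{2m}\fp^*$, so our nondegenerate invariant form is definite on it. Hence $\kappa\ne0$ as soon as $J_v\tau\neq0$.

By Proposition \ref{residual}, $\ell_v$ is a form on $A_\fq$. So $\eta(g)(\xi)=\ell_v(g\cdot\alpha(\xi))$ defines an $H$-invariant differential form $\eta$ of degree $2m+2n$ on $\D$. It is closed because $\alpha$ is a cocycle.

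Let $\Gamma$ be a torsion-free cocompact lattice in $H$. If $J_v\tau=0$, then $\int_{\Gamma\bs\D}\eta\wedge\tau=0$ by the definition of $J_v$. But this integral equals $\int_{\Gamma\bs\D_H}\eta$, which is a nonzero multiple of $\ell_v(\alpha(\xi_H))$. This contradicts Lemma \ref{vector}.
\end{proof}

\section{Distinction of cuspidal automorphic representations}

We return to the global groups. The endoscopic classification for the anisotropic group $G$ will be used in the following form.

\begin{enumerate}
\item[(C1)] $L^2([G])=\bigoplus_\psi L^2_\psi$. Here $\psi=\boxplus_i\,\Pi_i\boxtimes\St_{d_i}$ runs over formal sums of distinct terms, of total dimension $2n$. Each $\Pi_i$ is conjugate self-dual and cuspidal, and its Asai $L$-function has a pole at $s=1$ exactly when $d_i$ is even. The space $L^2_\psi$ is the near equivalence class defined by $\psi$, and the local components of its constituents lie in the local packets of $\psi$.
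\item[(C2)] At a finite place the packet is that of Mok. At a split place it consists of the one representation with the Langlands parameter attached to $\psi_v$.
\item[(C3)] At a real place, the members of the packet have the infinitesimal character given by $\psi_v$. If this is trivial, the packet is the Adams--Johnson packet. It consists of the cohomological representations with Levi subgroups $\prod\U(p_j,q_j)$, where $p_j+q_j$ runs through the $d_i$, each repeated as often as the degree of $\Pi_i$.
\item[(C4)] If the infinitesimal character is trivial at all real places, then $L^2_\psi$ is multiplicity free.
\end{enumerate}

The multiplicity formula for anisotropic unitary groups is proved in [CZ1, \S7], with local packets defined by theta lifts. These are identified with Mok's packets at finite places in [CZ2]. At real places, for the parameters in (C3), the identification follows from [Cos] and [MR], as explained in [CZ2]; see also [AMR]. Statement (C4) follows because these local packets are multiplicity free, by [Moe] and [AMR].

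The parameters of trivial infinitesimal character with all $d_i=2$ are exactly the $\Pi\boxtimes\St_2$ with $\Pi\in\cF$. In the next theorem $r$ may be zero.

\begin{theorem}\label{period}
Let $\Pi\in\cF$ and $\psi=\Pi\boxtimes\St_2$. Then $\pi(\Pi)$ occurs in $L^2_\psi$. The period over $[H]$ is nonzero on it, and is a multiple of $\bigotimes_{v\notin\Sigma}\ell_v$. The period vanishes on every other constituent of $L^2_\psi$.
\end{theorem}

\begin{proof}
Choose a split place $u$ at which $\Pi$ is unramified, and take $S$ containing $u$. Let $f_1,f_2$ be pure tensors in $\bigotimes_{v\notin\Sigma}\Sc_v$ which form a regular pair at $u$. We regard them as elements of $\Sc$ by taking the constant function $1$ at $\Sigma$. For a multi-index $i=(i_v)_{v\in\Sigma}$, put $\tau_i=\bigotimes\tau_{i_v}$ and $s_i=\prod s_{i_v}$. Then $f_1\otimes\tau_i$ and $f_2\otimes\tau_i$ lie in $\Sc'$.

We compare the two expansions \eqref{geom}. On $G$, the sum is over the polynomials elliptic at $\Sigma$. At $v\in\Sigma$ the orbital integral is ${\rm vol}(\U(2n))/{\rm vol}(\SU(2))^n$, which does not depend on $p$. On $G'$, after summing over $i$, Proposition \ref{thom} leaves the same polynomials, again with a constant factor at $\Sigma$. At the other places the orbital integrals on the two sides are equal, by Lemma \ref{orbits}. So for a constant $c_1>0$,
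\begin{equation}\label{rtf}
\langle\Theta_{f_1},\Theta_{f_2}\rangle_{[G]}=c_1\sum_is_i\,\langle\Theta_{f_1\otimes\tau_i},\Theta_{f_2\otimes\tau_i}\rangle_{[G']}.
\end{equation}

Now suppose that $f_1$ and $f_2$ are equal to $1_v$ outside $S$. Apply \eqref{rtf} to $t\cdot f_1$ and $f_2$, for $t\in\T^S$. By the spectral theorem, each side is the integral of $\lambda\mapsto\lambda(t)$ against a finite complex measure. This measure lives on the compact space of hermitian characters $\lambda$ of $\T^S$ bounded by the $L^1$-norm. By the Stone--Weierstrass theorem the two measures are equal.

We compare their masses at $\lambda_\Pi$. Propositions \ref{residual} and \ref{kappa} give
\begin{equation}\label{atom}
\langle E\Theta_{f_1},E\Theta_{f_2}\rangle_{[G]}=c_2\prod_{v\in S\smallsetminus\Sigma}\langle J_vf_{1,v},J_vf_{2,v}\rangle ,
\end{equation}
where $c_2=c_1c\,\kappa^{|\Sigma|}\neq0$, with $c$ the constant of Proposition \ref{residual}.

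Next we remove the condition at $u$. The image of $E$ lies in $L^2_\psi$, which is $\pi_u(\Pi)$-isotypic at $u$ by (C2). By the uniqueness of symplectic models [HR], the space $\Hom_{G_u}(\Sc_u,\pi_u(\Pi))$ is spanned by $J_u$. So when the other components are fixed, both sides of \eqref{atom} are multiples of $\langle J_uf_{1,u},J_uf_{2,u}\rangle$. By Proposition \ref{regular}, this pairing is nonzero on some regular pair. The two multiples are therefore equal, and \eqref{atom} holds for all $f_{1,u}$ and $f_{2,u}$.

It follows that $Jf\mapsto E\Theta_f$ is a well-defined equivariant embedding of $\bigotimes_{v\in S\smallsetminus\Sigma}\pi_v(\Pi)$ in the image of $E$, and is an isometry up to a scalar. Its image generates a copy of $\pi(\Pi)$. This is the only copy, by (C4).

Let $\varphi$ be a vector in a constituent of $L^2_\psi$. By (C3) it is invariant under $G_v$ for $v\in\Sigma$. For $S$ large we have $E\varphi=\varphi$, so \eqref{unfold} gives
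$$\int\cP(g\cdot\varphi)\,\overline{f(g)}\,dg=\langle\varphi,E\Theta_f\rangle .$$
If the constituent is not $\pi(\Pi)$, the right side vanishes for all $f$, and so $\cP(\varphi)=0$. If it is $\pi(\Pi)$, the right side is a fixed nonzero multiple of $(\varphi,Jf)$. By the definition of $J$, the period $\cP$ is then the same multiple of $\bigotimes\ell_v$.
\end{proof}

\begin{remark}
At each $v\notin\Sigma$, the distinguished member $\pi_v(\Pi)$ lies in the $L$-packet attached to the Arthur parameter. This is the packet which appears in Conjecture 3 of [DP]. The same local representations make up a residual representation on $G'$ and a cuspidal one on $G$.
\end{remark}

\section{Application to algebraic cycles}

From now on $r\geq1$. For a neat compact open subgroup $\cU=\prod\cU_v$ of $G(\A_f)$, put
$$Y=G(k)\bs\big(\D^r\times G(\A_f)/\cU\big).$$
This is a smooth projective variety. For $g\in G(\A_f)$, let $Z_g$ be the algebraic cycle of codimension $rm$ defined by the map
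$$H(k)\bs\big(\D_H^r\times H(\A_f)/(H(\A_f)\cap g\,\cU g^{-1})\big)\longrightarrow Y,\qquad(z,h)\mapsto(z,hg).$$
The classes of the $Z_g$ span a subspace $\mathcal Z\subset H^{2rm}(Y,\C)$ which is stable under the Hecke algebra of level $\cU$.

Matsushima's formula reads
$$H^\bullet(Y,\C)=\bigoplus_{\pi\subset L^2([G])}H^\bullet(\fg,\cK;\pi_\infty)\otimes\pi_f^{\,\cU}.$$
The staircase part $H^{\st}(Y)$ is the sum of the terms of degree $2rm$ for which $\pi_\infty$ is trivial at $\Sigma$ and is $A_\fq$ at the other real places. It has type $(rm,rm)$.

\begin{lemma}\label{rational}
The space $H^{\st}(Y)$ is the contribution to $H^{2rm}(Y,\C)$ of the parameters $\Pi\boxtimes\St_2$ with $\Pi\in\cF$. It is defined over $\Q$.
\end{lemma}

\begin{proof}
The representation $A_\fq$ determines the non-compact factors of its Levi subgroup, and those of $\U(1,1)^n$ already fill up the dimension $2n$. So by (C3), it occurs only for parameters with all $d_i=2$.

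Conversely, for such a parameter the members of the packet at a non-compact place have Levi subgroups $\prod\U(p_j,q_j)$ with $p_j+q_j=2$. Their cohomology begins in degree $n^2-\#\{j\mid p_j=1\}$. This is at least $2m$, with equality only for $A_\fq$. The first assertion follows.

For the second, choose a split place $u$ with $\cU_u=\cU_u^0$, and let $q$ be the cardinality of its residue field. The cuspidal constituents of any parameter contributing to $H^\bullet(Y,\C)$ are tempered, by [Car]. We claim that all $d_i$ are equal to $2$ exactly when the Satake parameter at $u$ is a union of pairs $\{x,qx\}$ and contains no triple $\{x,qx,q^2x\}$.

If all $d_i=2$, this condition holds by temperedness. A term with $d_i\geq3$ gives a triple. If all $d_i\leq2$, a term with $d_i=1$ gives an entry of absolute value $1$ with no partner. This proves the claim.

After multiplication by $q^{(2n-1)/2}$, the Satake parameters are the roots of a polynomial whose coefficients are rational Hecke operators. So the condition is invariant under ${\rm Aut}(\C)$, and the sum of the eigenspaces which satisfy it is defined over $\Q$.
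\end{proof}

\begin{lemma}\label{spherical}
Let $\Pi\in\cF$, and let $v$ be a finite place not split in $K$. A member of the packet of $\psi_v=\Pi_v\boxtimes\St_2$ which has a nonzero $\cU_v^0$-fixed vector is isomorphic to $\pi_v(\Pi)$.
\end{lemma}

\begin{proof}
The element $\psi_v(1,-1)=-1$ is central in the dual group. So the stable character of $\psi_v$ is the sum of the characters of the members of the packet, all with sign $+$. By [Mok, \S8.2], it also equals $\sum_\phi n(\phi)\,S_\phi$. Here $S_\phi$ is the sum of the standard characters of $G_v$ with Langlands parameter $\phi$. The integers $n(\phi)$ come from the expansion, in twisted standard characters, of the twisted character of the representation of $\GL_{2n}(K_v)$ attached to $\psi_v$.

Let $\phi_\psi$ be the Langlands parameter of that representation. Then $n(\phi_\psi)=1$. By [Ze, \S7], any other $\phi$ with $n(\phi)\neq0$ is obtained from $\phi_\psi$ by replacing linked segments by their union and intersection. In particular it is nontrivial on the Deligne $\SL_2$.

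We evaluate both expressions on the idempotent of $\cU_v^0$. The relative root system of $G_v$ is reduced. So the Gindikin--Karpelevich formula shows that the spherical constituent of an unramified principal series in dominant position is a Langlands quotient. In particular, a tempered spherical representation lies in a unitary unramified principal series, whose constituents form its $L$-packet.

By the Iwasawa decomposition, $S_\phi$ therefore takes the value $1$ if $\phi$ is the parameter of an unramified principal series, and $0$ otherwise. Only $\phi_\psi$ can contribute. So the spaces of fixed vectors in the packet have total dimension at most one, and they vanish unless $\Pi_v$ is unramified.

If $\Pi_v$ is unramified, then $\pi_v(\Pi)$ is spherical by the same formula. It belongs to the packet by Theorem \ref{period} and (C1).
\end{proof}

\begin{theorem}\label{hodge}
For every level $\cU$,
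$$\mathcal Z\cap H^{\st}(Y)=\bigoplus_{\Pi\in\cF}\pi_f(\Pi)^{\cU}.$$
If $\cU_v=\cU_v^0$ at every finite place $v$ not split in $K$, then $H^{\st}(Y)\subset\mathcal Z$. Thus $H^{\st}(Y)\cap H^{2rm}(Y,\Q)$ is a rational structure on $H^{\st}(Y)$ consisting of Hodge classes, and each of these is a rational linear combination of the classes of the algebraic cycles $Z_g$.
\end{theorem}

\begin{proof}
By Lemma \ref{rational} and (C4), $H^{\st}(Y)$ is a sum of simple Hecke modules $\pi_f^{\,\cU}$, each occurring exactly once in $H^{2rm}(Y,\C)$. Since $\mathcal Z$ is a submodule, $\mathcal Z\cap H^{\st}(Y)$ is the sum of those to which $\mathcal Z$ has a nonzero projection.

The space $\mathcal Z$ is stable under complex conjugation. So by Poincar\'e duality, its projection to $\pi_f^{\,\cU}$ is nonzero if and only if some $Z_g$ pairs nontrivially with the contribution of $\pi$ in degree $r(2m+2n)$. This contribution consists of the classes $\alpha^{\otimes r}\otimes\varphi_f$ with $\varphi_f\in\pi_f^{\,\cU}$. The integral of such a class over $Z_g$ is a nonzero constant times
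$$\cP\big(\alpha(\xi_H)^{\otimes r}\otimes g\cdot\varphi_f\big).$$

By Theorem \ref{period}, this is zero unless $\pi=\pi(\Pi)$ for some $\Pi\in\cF$. For $\pi=\pi(\Pi)$ it is a nonzero multiple of
$$\prod_{v\mid\infty,\ v\notin\Sigma}\ell_v(\alpha(\xi_H))\cdot\Big(\bigotimes_{v<\infty}\ell_v\Big)(g\cdot\varphi_f).$$
The first factor is nonzero by Lemma \ref{vector}. If $\varphi_f\neq0$, the second is nonzero for some $g$, because $\pi_f(\Pi)$ is irreducible. This proves the first assertion.

Suppose now that $\cU$ is standard at the non-split places, and that $\pi$ contributes to $H^{\st}(Y)$. Its parameter is $\Pi\boxtimes\St_2$ for some $\Pi\in\cF$. We have $\pi_v\cong\pi_v(\Pi)$ at split places by (C2), and at the other finite places by Lemma \ref{spherical}. So $\pi=\pi(\Pi)$, and $H^{\st}(Y)\subset\mathcal Z$. The last assertion follows from Lemma \ref{rational}, since the classes of the $Z_g$ are rational.
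\end{proof}

\begin{remark}
The cycles $Z_g$ are defined over number fields. So over a sufficiently large number field, the $\ell$-adic realization of $H^{\st}(Y)$, twisted by $\Q_\ell(rm)$, consists of Tate classes, and all of them are algebraic. Multiplying by the $rn$-th power of an invariant K\"ahler class gives the same conclusions in the dual degree $rn(n+1)$.
\end{remark}

\begin{remark}
There are many such classes. If the level at one split place is deep enough, there are automorphic characters $\chi_j$ of $\U(1)$ which are $t\mapsto t^{n+1-2j}$ at the real places and are trivial at all non-split finite places. The sum of the characters $z\mapsto\chi_j(z/\bar z)$ is an element $\Pi$ of $\cF$ which is unramified at the non-split places. The dimension of $\pi_f(\Pi)^\cU$ tends to infinity as the level at split places grows. More generally, every $\Pi\in\cF$ unramified at the non-split places contributes, whether it is cuspidal or not.
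\end{remark}

\begin{remark}
For deeper levels at non-split places, other members of the local packets may contribute to $H^{\st}(Y)$. The first part of Theorem \ref{hodge} shows that the cycles $Z_g$ do not reach their classes. Their algebraicity for $n\geq3$ is not addressed here, and would need other cycles.
\end{remark}

\end{document}
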